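\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\F{{\mathbb F}}\def\E{{\mathbb E}}
\def\calL{{\mathcal L}}\def\calS{{\mathcal S}}\def\calF{{\mathcal F}}
\def\calU{{\mathcal U}}\def\calV{{\mathcal V}}\def\calB{{\mathcal B}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title{Short Weyl sums to a prime modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\delta>0$, let $k$ be large in terms of $\delta$, and let $P$ be a polynomial of degree $k$ modulo a prime $p$. We show that
\[
\sum_{1\le x\le X}e^{2\pi iP(x)/p}\ll X^{1-k^{-1-\delta}}\qquad (p^\delta\le X\le p).
\]
For sums shorter than $p^{1/2}$, this replaces Vinogradov's saving of order $k^{-2}$ in the exponent by $k^{-1-o(1)}$. We also prove an analogue modulo $p$ of Vinogradov's mean value theorem that requires only $k^{1+\delta}$ pairs of variables.
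\end{abstract}
\maketitle

\section{Introduction}
A polynomial exponential sum to a prime modulus $p$ becomes much harder to estimate once its length falls below $p^{1/2}$. When $P\in\F_p[x]$ and $X$ is a natural number, write $e_p(z)=e^{2\pi iz/p}$ and
\[
f(P;X)=\sum_{1\le x\le X}e_p(P(x)).
\]
Suppose that $P$ has degree $k\ge 3$ and that $X\le p$. Weil's theorem gives $f(P;X)\ll p^{1/2}\log p$. For shorter sums one turns to Vinogradov's method. The sharp form of his mean value theorem \cite{BDG,Woo2019} yields
\begin{equation}\label{1.1}
f(P;X)\ll X^{1-1/(k(k-1))+\eps}\qquad (X\le p\le X^{k-1});
\end{equation}
see \cite[Theorem 5]{Bou}. Hu \cite{Hu} has recently obtained improvements when $X$ is close to $p^{1/k}$, and Kerr \cite{Kerr} has treated monomials. For general $P$ and $X=p^\delta$ with $\delta<1/2$ fixed, however, we know of no earlier bound whose saving in the exponent has larger order than $k^{-2}$ (compare the discussions in \cite{Hu,KS}). We obtain a saving close to $k^{-1}$, however small $\delta$ may be.

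\begin{theorem}\label{t1}
Let $0<\delta<1$, and let $k$ be sufficiently large in terms of $\delta$. Then whenever $p$ is prime, $P\in\F_p[x]$ has degree $k$, and $p^\delta\le X\le p$, one has
\[
f(P;X)\ll X^{1-k^{-1-\delta}}.
\]
\end{theorem}

The bound is uniform in $P$, so it holds on every interval of length $X$.

The corresponding mean value is the number $J_{s,k}(X;p)$ of solutions of
\begin{equation}\label{1.2}
\sum_{i=1}^s(x_i^j-y_i^j)\equiv 0\pmod p\qquad (1\le j\le k),
\end{equation}
with $1\le x_i,y_i\le X$. Systems of congruences of this kind go back to Mordell \cite{Mor} and Karatsuba \cite{Kar}. Mordell's argument, developed by Koh and Shparlinski \cite{KS}, gives $J_{s,k}(X;p)\ll X^{2s-k}$ for $s\ge k$ and $X\le p$. By lifting \eqref{1.2} to the integers one can save nearly $p^k$ in place of $X^k$, but only when $s$ is about $k^2/2$ or larger. Far fewer variables suffice.

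\begin{theorem}\label{t2}
Let $0<\delta<1$, let $k$ be sufficiently large in terms of $\delta$, and let $s\ge k^{1+\delta}$. Then whenever $p$ is prime and $p^\delta\le X\le p$, one has
\[
J_{s,k}(X;p)\ll X^{2s}p^{-(1-\delta)k}.
\]
\end{theorem}

Since $J_{s,k}(X;p)\ge\max\{X^s,X^{2s}p^{-k}\}$, neither the exponent of $p$ nor the number of variables can be much improved. The hypothesis that the modulus is prime cannot be dropped. If $p$ is replaced by $q=2^N$, then variables divisible by $2^{\lceil N/\sqrt s\,\rceil}$ already supply $X^{2s}q^{-O(\sqrt s)}$ solutions. Lewko \cite{Lew} has recently studied the system \eqref{1.2} over general subsets of finite fields, with applications to extractors. We do not use his results, and our concern is the dependence of $s$ on $k$ for intervals.

Both theorems follow from a large values estimate. Let $\Omega_k(X,\eta)$ be the set of $P\in\F_p[x]$ with $\deg P\le k$, $P(0)=0$ and $|f(P;X)|\ge Xp^{-\eta}$.

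\begin{theorem}\label{t3}
Let $0<\delta<1$, let $k$ be sufficiently large in terms of $\delta$, and let the prime $p$ be sufficiently large in terms of $k$ and $\delta$. Then whenever $p^\delta\le X\le p$, one has $|\Omega_k(X,k^{-\delta})|\le p^{\delta k}$.
\end{theorem}

We record one application to additive congruences.

\begin{theorem}\label{t4}
Under the hypotheses of Theorem \ref{t2}, let $P_1,\ldots,P_s\in\F_p[x]$ have degree $k$. Then the congruence $P_1(x_1)+\ldots+P_s(x_s)\equiv0\pmod p$ has $(1+O(1/p))X^s/p$ solutions with $1\le x_i\le X$.
\end{theorem}

When $X=p^\delta$, the usual argument based on \eqref{1.1} needs more than $k(k-1)/\delta$ variables, although it also applies to much smaller cubes (see \cite{CKOSW,Hu}).

We prove Theorem \ref{t3} by contradiction. In \S2 we use polynomial substitutions to turn $p^{\delta k}$ large values into nearly $p^K$ large values in a somewhat larger degree $K$. In \S3 we deduce that there is a small subset of $\F_p^K$ which is nearly closed under addition and nearly invariant under shifts of the underlying variable. This step is in the spirit of \cite{BGK}. In \S\S4 and 5 we show that no such set exists. Here we build on the entropy methods of Gowers, Green, Manners and Tao \cite{GGMT} and of Raghavan \cite{Rag}. The theorems are deduced in \S6. Since \S4 uses compactness, we obtain no explicit lower bound for the admissible degrees $k$.

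We write $[X]=\{1,\ldots,X\}$. Statements involving $\eps$ are asserted for every $\eps>0$. Unless we say otherwise, $k$ is large in terms of $\delta$, the prime $p$ is large in terms of $k$ and $\delta$, and implicit constants may depend on $\delta$, $\eps$, $k$ and $s$. Distances between probability laws are measured in total variation.

\section{Large values generated by substitution}
Throughout \S\S2 and 3 we put $\mu=c_0\delta$, where $c_0\le 1/20$ is a sufficiently small positive absolute constant, and
\[
a=\delta/8,\qquad M=\lfloor k^\mu\rfloor,\qquad K=\lfloor akM\rfloor .
\]
Thus $k\le K\le k^2$. We first show that the dilates of a dense set of degrees cover almost every degree.

\begin{lemma}\label{l21}
There is a number $c=c(\delta)\in(0,1)$ with the following property. Let $G$ be a set of at least $ak$ integers in $[ak+1,k]$. Then all but at most $K^{1-c}$ of the integers $j\in[K]$ satisfy
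\begin{equation}\label{2.1}
m(n-1)<j\le mn\quad\text{for some $n\in G$ and $m\in[M]$.}
\end{equation}
\end{lemma}

\begin{proof}
Implicit constants in this proof depend only on $\delta$. Richert \cite{Ric} showed that $\zeta(\sigma+it)\ll t^{100(1-\sigma)^{3/2}}(\log t)^{2/3}$ for $1/2\le\sigma\le1$ and $t\ge2$. We may therefore fix $\sigma\in(1/2,1)$ so that $\zeta(\sigma+it)\ll(1+|t|)^\beta$, where $\beta=\mu(1-\sigma)/4$. With braces denoting fractional parts, put
\[
R(x)=\sum_{n\in G}\Bigl(\Bigl\{\frac xn\Bigr\}-\Bigl\{\frac x{n-1}\Bigr\}\Bigr),\qquad
g(z)=\sum_{n\in G}\int_{n-1}^n u^{-z-1}\d u .
\]
On the line $z=\sigma+it$ one has $\int_0^\infty\{x\}x^{-z-1}\d x=-\zeta(z)/z$, and so $\int_0^\infty R(x)x^{-z-1}\d x=\zeta(z)g(z)$. Also $g(z)\ll k^{1-\sigma}/|t|$, and $\int|g(z)|^2\d t\ll k^{-2\sigma}$ by Plancherel's theorem. Applying that theorem again, and splitting the integral at $|t|=k^2$, we obtain
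\begin{equation}\label{2.2}
\int_0^\infty R(x)^2x^{-2\sigma-1}\d x\ll k^{4\beta-2\sigma}.
\end{equation}

Suppose that \eqref{2.1} fails for $j\in[K]$, and let $j-1<x<j$. If $n\in G$ and $x/n<m\le x/(n-1)$, then $m\le K/(ak)\le M$, and \eqref{2.1} holds. So there is no such integer $m$, and hence
\[
|R(x)|=x\sum_{n\in G}\frac1{n(n-1)}\ge ax/k.
\]
Each such $j$ therefore contributes $\gg k^{-2}K^{1-2\sigma}$ to \eqref{2.2}. Their number is $\ll K(k/K)^{2-2\sigma}k^{4\beta}\ll Kk^{-4\beta}$, and we may take $c=\beta$.
\end{proof}

We call a random polynomial $\sum b_jx^j$ \emph{free at $j$} when the conditional law of $b_j$, given the higher coefficients, has expected distance $O(1/p)$ from the uniform law on $\F_p$. By convexity, it suffices to check this after conditioning on any data that determine the higher coefficients.

\begin{lemma}\label{l22}
Suppose that $p^\delta\le X\le p$ and $|\Omega_k(X,k^{-\delta})|>p^{\delta k}$. Then for every natural number $Z\le p^{k^{-2\mu}}$, one has
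\begin{equation}\label{2.3}
|\Omega_K(Z,k^{-\delta/2})|\ge p^{K-2K^{1-c}}.
\end{equation}
\end{lemma}

\begin{proof}
We begin by pruning $\Omega_k(X,k^{-\delta})$. Take $n=1,\ldots,k$ in turn. Call a string of coefficients $(a_k,\ldots,a_{n+1})$ rich if it has at least $p^{\delta/4}$ continuations $a_n$ in the current set. Keep either the polynomials with a rich string or the others, whichever are more numerous. A later step deletes either all or none of the polynomials having a given string of this length, so the property selected persists. Let $G_0$ be the set of $n$ at which the rich strings were kept. Then $2^{-k}p^{\delta k}\le p^{|G_0|+\delta k/4}$, whence $|G_0|\ge\delta k/2$. Let $P_0$ be a random member of the final set, obtained by choosing $a_k,\ldots,a_1$ successively and uniformly among the available continuations.

Put $r=\lceil4/\delta\rceil$ and $Y=\lfloor p^{1/r}\rfloor$, so that $Y\le X^{1/4}$. Choose $y\in[X]$ and $q,q',h_i,h_i'\in[Y]$ uniformly and independently, and define
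\[
P_i(x)=P_{i-1}(x+h_i)-P_{i-1}(x+h_i')\quad(1\le i\le 2r),\qquad
P^*(x)=P_{2r}((q-q')x+y).
\]
If $F$ is a unimodular function on the integers and $|d|\le Y$, then
\[
\E_{y,q,q'}F(y+dq)\overline{F(y+dq')}=\E_y|\E_qF(y+dq)|^2\ge|\E_yF(y)|^2-O(1/Y).
\]
We apply this $2r$ times with $d=1$. We then apply it with $d=x-x'$, after shifting $y$ by $q'x-qx'$. With $C=2^{2r+1}$, we find that for all $x,x'\in[Y]$,
\begin{equation}\label{2.4}
\E\, e_p(P^*(x)-P^*(x'))=u+O(1/Y)\quad\text{for some real $u\in[p^{-Ck^{-\delta}},1]$.}
\end{equation}

Now let $n\in G_0$ with $n>2r$, and put $\Pi=\prod_i(h_i-h_i')$. Condition on $a_{n+1},\ldots,a_k$ and on $y,q,q',h_i,h_i'$. This fixes the coefficients of $P^*$ above degree $n-2r$. The coefficient of $x^{n-2r}$ is a constant plus
\[
\frac{n!}{(n-2r)!}(q-q')^{n-2r}\,\Pi\, a_n.
\]
Write $\Pi$ as a product of two independent factors, each containing $r$ differences. Each factor is an integer of absolute value less than $p$, and vanishes with probability $O(1/Y)$. By the divisor bound, it takes any non-zero residue with probability $O(p^{\eps-1})$. Thus, by Cauchy's inequality and orthogonality, $\E\, e_p(\xi\Pi)\ll Y^{-1}+p^{\eps-1/2}\ll Y^{-1}$ for $\xi\in\F_p^*$. If $\varphi$ is the conditional characteristic function of $a_n$, then expanding the square gives
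\[
\E_\Pi|\varphi(\xi\Pi)|^2\le p^{-\delta/4}+O(1/Y)\ll 1/Y\qquad(\xi\in\F_p^*).
\]
The event $q=q'$ has probability $1/Y$. So each non-trivial Fourier coefficient of the conditional law of the coefficient of $x^{n-2r}$ has expected modulus $O(Y^{-1/2})$.

Let $P$ be the sum of $4r$ independent copies of $P^*$. For $P$ the last bound becomes $O(Y^{-2r})=O(p^{-2})$. Hence $P$ is free at every member of
\[
G=\{n-2r:n\in G_0\}\cap[ak+1,k],
\]
and $|G|\ge ak$.

Next put $\phi_{m,0}(x)=x^m$ and $\phi_{m,i}(x)=x^m+x^{m-i}$ for $1\le i<m$. Take independent copies $P_{m,i}$ of $P$, and form
\[
R(x)=\sum_{1\le m\le M}\sum_{0\le i<m}P_{m,i}(\phi_{m,i}(x)).
\]
Fix $m\in[M]$ and $n\in G$. Condition on all $P_{m',i}$ with $m'\ne m$, and on the coefficients of the $P_{m,i}$ above degree $n$. This fixes the coefficients of $R$ above degree $mn$. Let $b_i$ be the coefficient of $x^n$ in $P_{m,i}$. The conditional law of $(b_0,\ldots,b_{m-1})$ has expected distance $O(1/p)$ from uniform. Up to constants, the coefficient of $x^{mn}$ in $R$ is $b_0+\ldots+b_{m-1}$. For $1\le i<m$, that of $x^{mn-i}$ is $nb_i$ plus a linear combination of $b_1,\ldots,b_{i-1}$. This linear map is invertible, so $R$ is free at every $j$ satisfying \eqref{2.1}.

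Each $\phi_{m,i}$ maps $[Z]$ into $[Y]$, because $2Z^M\le2p^{k^{-\mu}}\le Y$. Put $\eta=k^{-3\delta/4}$. By \eqref{2.4} and independence,
\[
|\E\, e_p(R(x)-R(x'))|\ge p^{-4rCM^2k^{-\delta}}-O(1/Y)\ge p^{-\eta}\qquad(x,x'\in[Z]).
\]
Let $R'$ be a conditionally independent copy of $R$, given the coefficients above degree $K$. Let $D$ be $R-R'$ with its constant term deleted. Then $\deg D\le K$, and Cauchy's inequality gives $\E\, e_p(D(x)-D(x'))\ge p^{-2\eta}$. It follows that $\E|f(D;Z)|^2\ge p^{-2\eta}Z^2$. Hence $D\in\Omega_K(Z,2\eta)$ with probability at least $\frac12p^{-2\eta}$.

On the other hand, by conditioning on $R'$ we see that $D$ is free at every $j\in[K]$ satisfying \eqref{2.1}. The joint law of these coefficients is thus within $O(1/p)$ of uniform. By Lemma \ref{l21},
\[
\tfrac12p^{-2\eta}\le|\Omega_K(Z,2\eta)|\,p^{-K+K^{1-c}}+O(1/p),
\]
and \eqref{2.3} follows.
\end{proof}

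\section{A set nearly invariant under shifts}
In this section $n\le K$ and $Z\le p$. Write $\gamma(x)=(x,x^2,\ldots,x^n)\in\F_p^n$, and let $\pi_l$ be the projection onto the first $l$ coordinates. To an affine map $g(x)=qx+y$, with $q\ne0$, we attach the linear map
\begin{equation}\label{3.1}
(L_gv)_j=\sum_{i=1}^j\binom ji q^iy^{j-i}v_i\qquad(1\le j\le n).
\end{equation}
Then $L_g(\gamma(x)-\gamma(x'))=\gamma(gx)-\gamma(gx')$ and $L_{gg'}=L_gL_{g'}$. These maps commute with the projections $\pi_l$. We write $T^y$ for $L_g$ when $g(x)=x+y$.

For a non-empty set $E\subseteq\F_p^n$, put
\[
\rho_E(x,x')=\frac{|(E+\gamma(x))\cap(E+\gamma(x'))|}{|E|},\qquad
\rho(E;Z)=\E_{x,x'\in[Z]}\,\rho_E(x,x').
\]
If $\nu$ is the law of $\gamma(x)$ for uniform $x\in[Z]$, then $\rho(E;Z)=\|1_E*\nu\|_2^2/|E|$. Norms are taken with respect to counting measure.

\begin{lemma}\label{l31}
Let $E$ and $F$ be non-empty subsets of $\F_p^n$.
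\begin{enumerate}
\item[(a)] One has $|E|\ge(\rho(E;Z)Z)^n/n!$.
\item[(b)] The non-empty sets $E_u=E\cap(F+u)$ satisfy $\sum_u|E_u|=|E||F|$ and
\[
\sum_u|E_u|\rho(E_u;Z)=|E||F|\,\E_{x,x'\in[Z]}\,\rho_E(x,x')\rho_F(x,x').
\]
\item[(c)] For $l\le n$, some subset $E'$ of $\pi_lE$ satisfies $\rho(E';Z)\ge\rho(E;Z)$.
\item[(d)] Let $0<\eta\le1\le A$, let $p$ be large in terms of $\eta$ and $A$, and suppose that $|\Omega_n(Z,\eta)|\ge p^{n-A}$. Then some $E'\subseteq\F_p^n$ satisfies $|E'|\le p^{9A}$ and $\rho(E';Z)\ge p^{-4\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Parseval's identity, $\rho(E;Z)$ is an average of $|\widehat\nu|^2$ with weights at most $|E|p^{-n}$. H\"older's inequality gives $\rho(E;Z)^n\le|E|Z^{-2n}J_{n,n}(Z;p)$, and Newton's identities give $J_{n,n}(Z;p)\le n!Z^n$. This proves (a).

Part (b) follows from the identity
\[
\sum_u|E_u\cap(E_u+z)|=|E\cap(E+z)|\,|F\cap(F+z)|.
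\]

For (c), let $E^{(t)}$ be the set of points having at least $t$ preimages in $E$ under $\pi_l$. Then $\sum_{t\ge1}|E^{(t)}|=|E|$ and $\sum_{t\ge1}|E^{(t)}\cap(E^{(t)}+\pi_lz)|\ge|E\cap(E+z)|$. So one of the sets $E^{(t)}$ will serve.

For (d), put $u_t=\|\nu^{*t}\|_2^2=p^{-n}\sum|\widehat\nu|^{2t}$, and take $t=\lceil A/\eta\rceil$. Then $u_t\ge p^{-A-2\eta t}$, which is at least $p^{-3\eta t}$ and at least $p^{-5A}$. The sequence $u_0=1,u_1,\ldots$ is log-convex, so $u_{t+1}\ge p^{-3\eta}u_t$. The function $\nu^{*t}$ has $O_{\eta,A}(\log p)$ non-empty dyadic level sets $E'=\{\lambda<\nu^{*t}\le2\lambda\}$. By the triangle inequality, one of them satisfies
\[
\lambda^2|E'|\rho(E';Z)\ge p^{-4\eta}u_t.
\]
Since $\lambda^2|E'|\le u_t$ and $\lambda^2|E'|\le1/|E'|$, both assertions follow.
\end{proof}

We use three standard facts on finite subsets of abelian groups \cite[Chapter 2]{TV}. The first two are Ruzsa's inequalities
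\begin{equation}\label{3.2}
|B||A-C|\le|A-B||B-C|,\qquad |A||B||A+B|\le|A-B|^3.
\end{equation}
The third is the Balog--Szemer\'edi--Gowers theorem. Suppose that at least $\beta|A|^2$ pairs from $A$ have their difference in a set of size at most $L|A|$, where $L\ge 1$. Then some $A'\subseteq A$ has $|A'|\gg\beta|A|$ and $|A'-A'|\ll(L/\beta)^{O(1)}|A|$, with absolute constants. Our use of the intersections in Lemma \ref{l31}(b) is akin to that of Katz and Koester \cite{KK}.

\begin{lemma}\label{l32}
Suppose that \eqref{2.3} holds for all $Z\le p^{k^{-2\mu}}$, and put $w_0=\lfloor K/\log K\rfloor$. Then there are an integer $n$ with $w_0\le n\le K$, and a set $E\subseteq\F_p^n$, such that $p\le|E|\le p^{K^{1-c/2}}$ and
\begin{equation}\label{3.3}
|\pi_{n-w_0}E|\ge|E|^{0.99},\qquad |E+T^yE|\le|E|^{1.01}\quad(0\le y\le p^{1/\sqrt K}).
\end{equation}
\end{lemma}

\begin{proof}
Put $Q=\lfloor p^{k^{-3\mu}}\rfloor$, $I=\lfloor(\delta\log k)/12\rfloor$ and $\tau=40c_0$. For $0\le i\le I$, put
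\[
Z_i=Q^{2(I+1-i)},\qquad \eta_i=4\cdot20^ik^{-\delta/2}.
\]
Then $Z_0\le p^{k^{-2\mu}}$, $\eta_I\le4k^{-\delta/4}$ and $Iw_0\le K/2$. Let $m_i$ be the least size of a set $E\subseteq\F_p^n$, where $K-iw_0\le n\le K$, such that $\rho(E;Z_j)\ge p^{-\eta_i}$ for some $j\le i$. Parts (d) and (a) of Lemma \ref{l31} show that
\[
p^{18K^{1-c}}\ge m_0\ge m_1\ge\ldots\ge m_I\ge Q^{K/2}.
\]
Thus $\log m_0\le k^{3\mu}\log m_I$. Since $k^{-3\mu/I}\ge1-\tau$, there is an index $i<I$ with $m_{i+1}\ge m_i^{1-\tau}$.

Write $m=m_i$ and $\alpha=p^{-\eta_i}$, and note that $1/\alpha\le p\le m^\tau$. Let $E_0\subseteq\F_p^n$ and $Z=Z_j$ realise the minimum $m_i$. For every set $F$ in dimension $n$ or $n-w_0$, we then have
\begin{equation}\label{3.4}
\max\{\rho(F;Z),\rho(F;Z/Q^2)\}\ge\alpha^{20}\quad\Longrightarrow\quad|F|\ge m^{1-\tau}.
\end{equation}
Implicit constants in the rest of this proof are absolute.

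We first pass to a subset with a small difference set. Suppose that $F\subseteq E_0$ satisfies $\|1_F*\nu\|_2^2\ge\alpha m/4$. Then $|F|\ge\alpha m/4$ and $\rho(F;Z)\ge\alpha/4$. Put $F_u=F\cap(F+u)$, and consider those $u$ with $\rho(F_u;Z)\ge\alpha^2/32$. By Lemma \ref{l31}(b) and Cauchy's inequality, they account for the differences of at least $\alpha^2|F|^2/32$ pairs from $F$. By \eqref{3.4}, there are at most $m^{1+\tau}$ of them. The Balog--Szemer\'edi--Gowers theorem gives $F'\subseteq F$ with $|F'|\gg\alpha^3m$ and $|F'-F'|\le m^{1+O(\tau)}$.

Starting with $E_0$, remove such pieces $F'$ until the remainder $F$ satisfies $\|1_F*\nu\|_2^2<\alpha m/4$. There are $O(\alpha^{-3})$ pieces. By the triangle inequality one of them, say $E$, has $\|1_E*\nu\|_2^2\gg\alpha^7m$. Hence
\begin{equation}\label{3.5}
\rho(E;Z)\ge\alpha^8,\qquad|E-E|\le m^{1+O(\tau)}.
\end{equation}
Lemma \ref{l31}(c) and \eqref{3.4} show that $m^{1-\tau}\le|\pi_{n-w_0}E|\le|E|\le m$.

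We next compare $E$ with its images. Put $\phi_x=|E|^{-1/2}1_{E+\gamma(x)}$, so that $\rho_E(x,x')=\langle\phi_x,\phi_{x'}\rangle$. Fix any $q\in[Q]$, and let $x,x'\in[Z/Q^2]$ and $y,y'\in[Z]$ be uniform. For each $x$, the vectors $\E_y\phi_{x+y}$ and $\E_{y'}\phi_{qx+y'}$ are within $O(1/Q)$ of $\E_y\phi_y$. So by convexity,
\begin{align*}
\E\,\rho_E(x+y,x'+y)\rho_E(qx+y',qx'+y')
&=\E_{y,y'}\|\E_x\,\phi_{x+y}\otimes\phi_{qx+y'}\|^2\\
&\ge\alpha^{16}-O(1/Q).
\end{align*}
The error is negligible because $3\mu<\delta/4$, and so are the terms with $y=y'$. We may therefore fix $y\ne y'$ for which the average over $x,x'$ is at least $\alpha^{17}$.

Put $g_1(x)=x+y$ and $g_2(x)=qx+y'$. For any $g$ one has $\rho_E(gx,gx')=\rho_{L_g^{-1}E}(x,x')$. By Lemma \ref{l31}(b) and \eqref{3.4}, the set $L_{g_1}^{-1}E$ meets some translate of $L_{g_2}^{-1}E$ in at least $m^{1-\tau}$ points. Take this intersection as $B$ in the first inequality of \eqref{3.2}, and use \eqref{3.5}. We see that $g=g_2g_1^{-1}$, which has slope $q$, satisfies
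\begin{equation}\label{3.6}
d(g):=\log(|E-L_gE|/|E|)\ll\tau\log m.
\end{equation}

When $q=1$, this map is a translation by some $b\ne0$. Its conjugate by the map of slope $q$ just found is the translation by $qb$. Now $d(g^{-1})=d(g)$, and $d(gg')\le d(g)+d(g')$ by \eqref{3.2}. So \eqref{3.6} holds for the translation by $qb$, for every $q\in[Q]$. The second inequality of \eqref{3.2} then gives
\[
|E+T^{qb}E|\le m^{1+O(\tau)}\qquad(0\le q\le Q).
\]
Finally, replace $E$ by $L_gE$ with $g(x)=x/b$, which has the effect of making $b=1$. Since $Q\ge p^{1/\sqrt K}$, the lemma follows when $c_0$ is small enough.
\end{proof}

\section{An entropy argument, I: extremal sources}
This section and the next are devoted to the following result.

\begin{theorem}\label{t41}
Let $0<c<1$, let $K$ be sufficiently large in terms of $c$, and let $p$ be sufficiently large in terms of $K$. Put $w_0=\lfloor K/\log K\rfloor$, and let $w_0\le n\le K$. Then no set $E\subseteq\F_p^n$ with $p\le|E|\le p^{K^{1-c}}$ satisfies \eqref{3.3}.
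\end{theorem}

Suppose otherwise. Then there is a sequence of counterexamples in which $K\to\infty$, and in which $p$ exceeds any function of $K$ that we care to prescribe. In \S\S4 and 5 all objects depend on the term of this sequence. Asymptotic notation refers to the sequence, and we pass to subsequences freely. We put $N=\lfloor p^{1/\sqrt K}\rfloor$.

Shannon entropy $H$ and mutual information $I$ are taken to base $p$. For independent random vectors $A,B,C$, one has the inequalities of Kaimanovich and Vershik \cite{KV} and of Ruzsa (see \cite{Tao}),
\begin{align}
H(A+B+C)-H(A+B)&\le H(A+C)-H(A),\label{4.1}\\
H(C)+H(A-B)&\le H(A+C)+H(B+C).\label{4.2}
\end{align}
By averaging, they also hold conditionally.

A \emph{system} $(U_1,\ldots,U_r;W)$ consists of random vectors $U_i\in\F_p^n$, for some $n\le K$, and a finite-valued random variable $W$. The conditional law of $(U_1,\ldots,U_r)$ given $W$ is a random measure. The \emph{drift} of the system is the distance between the law of this random measure and the law of its image under $T$, acting on every $U_i$. The drift cannot increase under a construction, possibly random, that is applied to the conditional law and commutes with $T$. This covers projecting by $\pi_l$, taking integral linear forms in the $U_i$, adjoining such forms to $W$, and taking conditionally independent copies. Taking $m$ independent copies of the whole system multiplies the drift by at most $m$.

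A \emph{source} is a system $\calU=(U;W)$ with $r=1$. With independent copies $(U_i,W_i)$, put
\[
h_m(\calU)=H(U_1+\ldots+U_m\mid W_1,\ldots,W_m).
\]
We call $h_1(\calU)$ the entropy of $\calU$. A source of entropy $h$ is \emph{admissible} when
\begin{enumerate}
\item[(A1)] its drift is at most $N^{-1+o(1)}$;
\item[(A2)] $K^{-o(1)}\le h\le K^{1-c+o(1)}$;
\item[(A3)] $H(U\mid\pi_{n-w}U,W)=o(h)$ for some $w\le n$ with $w=K^{1-o(1)}$.
\end{enumerate}

The set $E$ supplies such a source. Let $W$ be uniform on $[N]$, and let $U$ be uniform on $T^WE$. The drift is at most $1/N$, the entropy is $h=\log_p|E|$, and $h_2\le1.01h$. Each fibre of $\pi_{n-w_0}$ in $E$ has size at most $|E+E|/|\pi_{n-w_0}E|\le|E|^{0.02}$. Hence $H(\pi_{n-w_0}U\mid W)\ge0.98h$. Among the last $w_0$ coordinates take $\lfloor\log K\rfloor$ consecutive blocks of length $K^{1-o(1)}$. By the chain rule, one block has entropy $o(h)$ given $W$ and all earlier coordinates. Deleting the coordinates after this block gives an admissible source with $h_2/h_1\le1.01/0.98$.

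As in the method of Petridis \cite{Pet}, we minimise a growth ratio. Let $\kappa$ be the infimum of $\lim h_2/h_1$ over all admissible sources, defined along any subsequence on which the limit exists. Then $1\le\kappa\le1.1$. We call an admissible source \emph{extremal} when $h_2/h_1\to\kappa$. Such sources exist by diagonalisation. Indeed, take sources whose limiting ratios tend to $\kappa$, and select from the $j$th a term so far along that all its error terms $o(1)$ are below $1/j$. Our aim in this section is to prove that $\kappa=1$.

The basic tool is a form of the fibring inequality of \cite{GGMT}. Given a system $(U_1,\ldots,U_r;W)$, let $L_1,\ldots,L_r$ be integral linear forms in the $U_i$ that are linearly independent modulo $p$. Put $\calV_j=(L_j;W,L_1,\ldots,L_{j-1})$. Then
\begin{equation}\label{4.3}
\sum_jh_1(\calV_j)=H(U_1,\ldots,U_r\mid W),\qquad \sum_jh_2(\calV_j)\le\sum_ih_2(U_i;W).
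\end{equation}
The first relation is the chain rule. For the second, let primes denote an independent copy of the system. Then
\[
h_2(\calV_j)\le H(L_j+L_j'\mid W,W',L_1+L_1',\ldots,L_{j-1}+L_{j-1}').
\]
The right hand sides sum to $H(U_1+U_1',\ldots,U_r+U_r'\mid W,W')$, and subadditivity finishes the argument.

Call a system, with $r$ fixed, \emph{regular} when it satisfies (A1), the sources $(U_i;W)$ are extremal with entropies asymptotic to a common value $h$, and $H(U_1,\ldots,U_r\mid W)\sim rh$.

\begin{lemma}\label{l42}
Let $(U_1,\ldots,U_r;W)$ be regular, and let $\calL$ be a fixed finite set of integral linear forms. Then there is a projection $\pi_l$ with the following property. After each $U_i$ is replaced by $\pi_lU_i$, the system is still regular, and every source $(L_j;W,L_1,\ldots,L_{j-1})$ with $L_1,\ldots,L_j\in\calL$ and entropy $\gg h$ is extremal.
\end{lemma}

\begin{proof}
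We may suppose that $\calL$ contains the coordinate forms $U_i$. Choose a value of $w$ for which (A3) holds for every $U_i$. Among the last $w$ coordinates take $\lfloor\log K\rfloor$ consecutive blocks of length $w'=K^{1-o(1)}$. Since $\sum_{L\in\calL}H(L\mid W)\ll h$, one block, ending at $l$ say, satisfies
\begin{equation}\label{4.4}
H(\pi_lL\mid\pi_{l-w'}L,W)=o(h)\qquad(L\in\calL).
\end{equation}
Projecting by $\pi_l$ changes the individual and joint entropies of the $U_i$ by $o(h)$, and it does not increase $h_2(U_i;W)$. The projected sources are admissible by \eqref{4.4}, and so they remain extremal by the definition of $\kappa$. Thus the system remains regular.

Given $L_1,\ldots,L_j$, discard any form that depends linearly on its predecessors, and complete the list to a basis using coordinate forms. If one of the sources $\calV_i$ in \eqref{4.3} has entropy $\gg h$, then it is admissible by \eqref{4.4}, and so $h_2(\calV_i)-\kappa h_1(\calV_i)\ge-o(h)$. This inequality is trivial if the entropy is $o(h)$. By \eqref{4.3} and regularity, these differences have sum at most $o(h)$. Hence each of them is $o(h)$.
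\end{proof}

We next find an extremal source whose conditional laws behave like cosets of subgroups. As in the last stage of \cite{GGMT}, the argument uses the sums $U_1+U_j$ conditioned on $U_1+\ldots+U_4$. Here, however, we have no small torsion.

\begin{lemma}\label{l43}
There is an extremal source $(U;W)$, of entropy $h$ say, such that
\begin{equation}\label{4.5}
H(U+U'\mid W)=h+o(h),
\end{equation}
where $U'$ is a conditionally independent copy of $U$ given $W$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the infimum of $\lim H(A+B\mid W)/h$ over regular systems $(A,B;W)$. Plainly $\lambda\ge1$. Two conditionally independent copies of an extremal source form a regular system. By adding an independent copy of the source and applying \eqref{4.1}, we see that $\lambda\le2\kappa-1<2$. The infimum is attained, again by diagonalisation, and we take $(A,B;W)$ to attain it. We shall show that $\lambda=1$. All constructions and entropies in this proof are conditional on $W$.

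We use a coupling of the kind found in \cite{LS}. Draw $A_1$ from the law of $A$. Draw $B_1,\ldots,B_4$ independently from the law of $B$ given $A=A_1$. Then draw $A_2,A_3,A_4$ independently from the law of $A_1$ given $\mathbf B=(B_1,\ldots,B_4)$. The joint law is symmetric in the $A_i$ and in the $B_j$, and every pair $(A_i,B_j)$ has the law of $(A,B)$. We have $H(A_1,\mathbf B)\sim5h$, and so $H(A_1\mid\mathbf B)\sim h$. The eight vectors therefore have joint entropy $\sim8h$, and they form a regular system. Put
\[
U_i=A_i+B_i,\qquad V_j=U_1+U_j\quad(2\le j\le4),\qquad S=U_1+U_2+U_3+U_4.
\]
Apply Lemma \ref{l42} to all forms with coefficients $0$ and $1$. By the minimality of $\lambda$, we still have $H(A_i+B_j)\sim\lambda h$. Two such forms, conditioned on others, make a regular system provided that their entropies are asymptotically equal and $\gg h$, and their mutual information is $o(h)$.

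For the moment we measure entropy in units of $h$ and omit errors $o(1)$. The pair $(U_1,U_2)$ is regular with entropy $\lambda$, so $H(V_2)\ge\lambda^2$. The pair $(A_1,B_2)$, conditioned on $U_1$ and $U_2$, is regular with entropy $2-\lambda$. Therefore
\begin{align*}
\lambda(2-\lambda)&\le H(A_1+B_2\mid U_1,U_2)\le H(A_1+B_2\mid V_2)\\
&=H(A_1+B_2,A_2+B_1)-H(V_2)\le2\lambda-H(V_2).
\end{align*}
Thus $H(V_2)=\lambda^2$.

Now change the unit to $\lambda h$. The $U_i$ are exchangeable, with $H(U_i)=1$, joint entropy $4$, and $H(U_i+U_j)=\lambda$ for $i\ne j$. The regular pair $(U_1+U_2,U_3+U_4)$ gives $H(S)\ge\lambda^2$. The pair $(U_1,U_3)$, conditioned on $V_2$ and $S$, is regular with entropy $2-\lambda$. Hence
\[
\lambda(2-\lambda)\le H(V_3\mid V_2,S)\le H(V_3\mid S)=2\lambda-H(S)\le\lambda(2-\lambda).
\]
Equality holds throughout. So $(V_2,V_3)$, conditioned on $S$, is regular with entropy $\lambda(2-\lambda)$, and consequently
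\begin{equation}\label{4.6}
H(V_2+V_3\mid S)\ge\lambda^2(2-\lambda).
\end{equation}

On the other hand, $V_2+V_3+V_4-S=2U_1$. As $p$ is odd, the vectors $S,V_2,V_3,V_4$ determine all the $U_i$. Hence
\[
H(V_4\mid V_2,V_3,S)=4-\lambda^2-2\lambda(2-\lambda)=(2-\lambda)^2.
\]
Using the same identity again, we obtain
\begin{align*}
H(V_2+V_3\mid S)&=H(V_2+V_3\mid V_4,S)+I(V_2+V_3;V_4\mid S)\\
&\le H(U_1\mid V_4)+I(V_2,V_3;V_4\mid S)\\
&=(2-\lambda)+\lambda(2-\lambda)-(2-\lambda)^2=(2\lambda-1)(2-\lambda).
\end{align*}
Comparison with \eqref{4.6} gives $\lambda^2\le2\lambda-1$, whence $\lambda=1$.

It remains to apply the entropic Balog--Szemer\'edi--Gowers argument of \cite{Tao,GGMT}. Return to $(A,B;W)$, and put $Z=A+B$, so that $H(Z)\sim h$. By Lemma \ref{l42} we may suppose that the source $(A;W,Z)$, whose entropy is $\sim h$, is extremal. Let $(A',B')$ be a conditionally independent copy of $(A,B)$ given $Z$, and put $D=A-B'=A'-B$. Then $H(D,A,B)=2H(A,B)-H(Z)\sim3h$. By submodularity,
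\[
H(D)+H(D,A,B)\le H(D,A)+H(D,B)=H(A,B')+H(A',B)\le4h+o(h).
\]
Since $A+A'=D+Z$, we have $H(A+A'\mid Z)\le H(D)\le h+o(h)$. So the source $(A;W,Z)$ satisfies \eqref{4.5}.
\end{proof}

The conditional laws in Lemma \ref{l43} still vary with $W$. We now compare them. This step plays the part of the theorem of Bergman and Lenstra \cite{BL} on uniformly commensurable subgroups.

\begin{lemma}\label{l44}
One has $\kappa=1$.
\end{lemma}

\begin{proof}
Fix an integer $t\ge1$. Take $2^{t+1}$ independent copies $(U_i,W_i)$ of the source in Lemma \ref{l43}. Together they form a regular system. Apply Lemma \ref{l42} to all forms with coefficients $0$ and $\pm1$, noting that projection preserves \eqref{4.5}. Put
\[
d=H(U_1-U_2\mid W_1,W_2),\qquad \calF=(U_1;W_1,W_2,U_1-U_2).
\]
By \eqref{4.2} we have $d\le(2\kappa-1)h+o(h)$. Thus $\calF$ has entropy
\[
h'=2h-d\ge(3-2\kappa)h-o(h).
\]
Lemma \ref{l42} shows that $(U_1-U_2;W_1,W_2)$ is extremal. The same holds for the sum of $2^i$ independent copies of $\calF$, for each $i\le t$. Hence
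\begin{equation}\label{4.7}
h_{2^i}(\calF)\sim\kappa^ih'\qquad(0\le i\le t).
\end{equation}

Let $\mu_i$ be the law of $U_i$ given $W_i$. For each of the pairs $ij=12,34,14$, draw $F_{ij}$ from $\mu_i$ and $G_{ij}$ from $\mu_j$. These draws are independent of one another and of the $U_i$, given the $W_i$. Write $H^*$ for entropy conditional on $W_1,\ldots,W_4$ and on the three differences $F_{ij}-G_{ij}$. Under this conditioning the vectors $U_1,\ldots,U_4,F_{12},F_{34},F_{14}$ are independent, and $F_{ij}$ differs from $G_{ij}$ by a constant. By \eqref{4.5}, both $H^*(U_i+F_{ij})$ and $H^*(U_j+F_{ij})$ are at most $h+o(h)$. So by \eqref{4.1}, adding $F_{ij}$ to a sum of the other vectors that includes $U_i$ or $U_j$ raises $H^*$ by only $o(h)$.

Put $F=F_{12}+F_{34}+F_{14}$. Each of our three pairs meets both $\{1,3\}$ and $\{2,4\}$. Hence $H^*(U_1+U_3+F)$ and $H^*(U_2+U_4+F)$ are at most $\kappa h+o(h)$. By \eqref{4.2} and \eqref{4.7},
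\begin{align*}
H^*(F)&\le2\kappa h-H^*(U_1-U_2+U_3-U_4)+o(h)\\
&=\kappa(2h-d)+o(h)=H^*(F_{12}+F_{34})+o(h).
\end{align*}
Apply \eqref{4.1} to this estimate, and observe that the pairs $12$ and $34$ both meet $\{2,3\}$. We obtain
\begin{align*}
H^*(U_2+U_3+F_{14})&\le H^*(U_2+U_3+F)\\
&\le H^*(U_2+U_3+F_{12}+F_{34})+o(h)\le H^*(U_2+U_3)+o(h).
\end{align*}
But $(F_{14};W_1,W_4,F_{14}-G_{14})$ is a copy of $\calF$ independent of $U_2,U_3,W_2,W_3$. By \eqref{4.1}, adding $2^t$ independent copies of $\calF$ to $U_2+U_3$ also costs only $o(h)$. Thus $h_{2^t}(\calF)\le\kappa h+o(h)$. From \eqref{4.7} we conclude that $\kappa^t(3-2\kappa)\le\kappa$. Since $t$ is arbitrary and $1\le\kappa\le1.1$, it follows that $\kappa=1$.
\end{proof}

\section{An entropy argument, II: growth along shifts}
Let $B$ be the power of $2$ with $K^7\le B<2K^7$. We derive incompatible upper and lower bounds for $h_B$. The upper bound uses Raghavan's device \cite[\S3]{Rag} of conditioning one summand on a long sum.

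\begin{lemma}\label{l51}
There are a source $\calU=(U;W)$ in some dimension $n\le K$, and an integer $w=K^{1-o(1)}$, such that the drift of $\calU$ is at most $N^{-3/4}$ and
\[
H(\pi_{n-w}U\mid W)\ge1/K,\qquad h_B(\calU)\le K^{1-c/4}.
\]
\end{lemma}

\begin{proof}
Put $\xi=c/20$ and $\Phi=h_2-(1+\xi)h_1$. Start with an extremal source, of entropy $h$ and with $w$ as in (A3). By Lemma \ref{l44}, it has $\Phi\le-\xi h/2$. Given the current source $\calU$, take independent copies and define
\[
\calS_m=(U_1+\ldots+U_m;W_1,\ldots,W_m),\qquad
\calU^{(m)}=(U_1;W_1,\ldots,W_m,U_1+\ldots+U_m).
\]
If $\Phi(\calU^{(m)})<\Phi(\calU)-\xi h/(2B)$ for some $m$ with $2\le m\le B$, replace $\calU$ by $\calU^{(m)}$, and repeat. Each step only enlarges the conditioning. Hence, throughout,
\[
-\xi h\le-\xi h_1(\calU)\le\Phi(\calU)\le-\xi h/2.
\]
So the process stops after at most $B$ steps, and the final source has entropy at least $h/2$. Its drift is at most $B^BN^{-1+o(1)}\le N^{-3/4}$. By (A3) and (A2), it satisfies $H(\pi_{n-w}U\mid W)\ge h/2-o(h)\ge1/K$.

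For the final source, apply \eqref{4.3} to the pair $(U_1,U_2+\ldots+U_m)$. This gives
\[
\Phi(\calS_m)+\Phi(\calU^{(m)})\le\Phi(\calU)+\Phi(\calS_{m-1}).
\]
The stopping rule now shows that $\Phi(\calS_m)\le\Phi(\calS_{m-1})+\xi h/(2B)$, and so $\Phi(\calS_m)\le0$ for $m\le B$. In other words, $h_{2m}(\calU)\le(1+\xi)h_m(\calU)$. Therefore $h_B(\calU)\le B^{2\xi}h\le K^{1-c/4}$.
\end{proof}

For the lower bound we average over the shifts $T^yv$ of a non-zero vector $v$. This produces a Weyl sum in $y$ whose degree is governed by the first non-zero coordinate of $v$. The same device is used for inhomogeneous Vinogradov systems by Brandes and Hughes \cite{BH} and by Wooley \cite[\S2]{Woo2023}.

\begin{lemma}\label{l52}
Let $\calU=(U;W)$ be a source in dimension $n\le K$ with drift at most $N^{-3/4}$. Suppose that $w\ge K^{2/3}$ and $H(\pi_{n-w}U\mid W)\ge1/K$. Then $h_B(\calU)\ge w/5$.
\end{lemma}

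\begin{proof}
Write $\pi=\pi_{n-w}$. Let $\calB$ be the event that the value taken by $\pi U$ has probability at most $p^{-1/(2K)}$ given $W$. Then
\[
H(\pi U\mid W)\le1/(2K)+K\,{\mathbb P}(\calB)+1/\log p,
\]
and so ${\mathbb P}(\calB)\ge1/(3K^2)$. Hence, with probability at least $1/(6K^2)$, the event $\calB$ occurs and ${\mathbb P}(\calB\mid W)\ge1/(6K^2)$.

Adjoin the indicator of $\calB$ to $W$. This construction commutes with $T$, so it increases neither the drift nor $h_B$. Call a measure \emph{diffuse} if every fibre of $\pi$ has mass at most $p^{-1/(3K)}$. This property is invariant under $T$, and the new conditional law of $U$ is diffuse with probability at least $1/(6K^2)$. Let $\calV=(V;W')$ be the source obtained by conditioning on this event. Its drift is at most $6K^2N^{-3/4}$. Among $B$ independent copies of $\calU$, at least $K^4$ are diffuse with probability at least $1/2$. Since discarding independent summands cannot increase entropy,
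\begin{equation}\label{5.1}
h_B(\calU)\ge\tfrac12h_{K^4}(\calV).
\end{equation}

Let $D$ be the difference of two conditionally independent copies of $V$ given $W'$. Then ${\mathbb P}(\pi D=0)\le p^{-1/(3K)}$. Put $Y=\lfloor N^{1/2}\rfloor$. For $y\in[Y]$, the laws of $D$ and $T^yD$ are within $6K^2N^{-1/4}$ of each other.

Suppose that the last non-zero coordinate of $a\in\F_p^n$ has index $j>n-w/2$, and that the first non-zero coordinate of $v$ has index $i\le n-w$. By \eqref{3.1}, the polynomial $a\cdot T^yv$ in $y$ has leading term $\binom jia_jv_iy^{j-i}$. Its degree lies between $w/2$ and $K$, and so $Y\le p\le Y^{j-i-1}$. Hence \eqref{1.1} gives $\E_{y\in[Y]}\,e_p(a\cdot T^yv)\ll_KY^{-1/K^2}$. Combining these three estimates, we find that
\[
|\E\, e_p(a\cdot D)|\le p^{-K^{-3}}
\]
for all but at most $p^{n-w/2}$ vectors $a$.

By orthogonality, a sum of $K^4$ independent copies of $D$ vanishes with probability at most $p^{-w/2}+p^{-K}$. This probability is the expected collision probability of the conditional law of a sum of $K^4$ copies of $\calV$. By Jensen's inequality, $h_{K^4}(\calV)\ge w/2-1$. The lemma now follows from \eqref{5.1}.
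\end{proof}

\begin{proof}[The proof of Theorem \ref{t41}]
The source supplied by Lemma \ref{l51} meets the hypotheses of Lemma \ref{l52}. Thus $K^{1-o(1)}\le h_B(\calU)\le K^{1-c/4}$, which is impossible.
\end{proof}

\section{Large values, mean values and pointwise bounds}

\begin{proof}[The proof of Theorem \ref{t3}]
If $|\Omega_k(X,k^{-\delta})|>p^{\delta k}$, then Lemmas \ref{l22} and \ref{l32} produce a set $E$ that contradicts Theorem \ref{t41}, applied with $c/2$ in place of $c$. That theorem is applicable because $c$ depends only on $\delta$, while $k\le K\le k^2$.
\end{proof}

In the remaining proofs we may assume that $p$ is large, by adjusting the implicit constants.

\begin{proof}[The proof of Theorem \ref{t2}]
By orthogonality, $J_{s,k}(X;p)$ is the mean of $|f(P;X)|^{2s}$ over the $p^k$ polynomials with $\deg P\le k$ and $P(0)=0$. We treat the members of $\Omega_k(X,k^{-\delta})$ trivially. Then Theorem \ref{t3} gives
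\[
J_{s,k}(X;p)\le X^{2s}\bigl(p^{-(1-\delta)k}+p^{-2sk^{-\delta}}\bigr)\le2X^{2s}p^{-(1-\delta)k}.\qedhere
\]
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
Put $\sigma=k^{-1-\delta}$, and suppose that $|f(P;X)|\ge X^{1-\sigma}$. Let $Y=\lfloor X^{1/2}\rfloor$, so that $Y\ge p^{\delta/3}$. For every $x\in[Y]$ we have
\[
|\E_{y\in[X]}\,e_p(P(x+y))|\ge\tfrac12p^{-\sigma}.
\]
Choose $y_i,y_i'\in[X]$ uniformly and independently, and put
\[
R(x)=\sum_{i=1}^{k-1}\bigl(P(x+y_i)-P(x+y_i')\bigr).
\]
Then $\E f(R;Y)\ge(\frac12p^{-\sigma})^{2k-2}Y\ge2p^{-2k\sigma}Y$. Since $2k\sigma\le k^{-\delta/3}$, the polynomial $R-R(0)$ lies in $\Omega_k(Y,k^{-\delta/3})$ with probability at least $p^{-2k\sigma}\ge1/p$.

Because $P$ has degree exactly $k$, the polynomial $R-R(0)$ and the $y_i'$ determine the first $k-1$ power sums of the $y_i$ modulo $p$. By Newton's identities, they determine the $y_i$ up to order. So no polynomial occurs with probability exceeding $(k-1)!X^{1-k}$. Hence
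\[
|\Omega_k(Y,k^{-\delta/3})|\ge\frac{X^{k-1}}{p\,(k-1)!}>p^{\delta k/3}.
\]
This contradicts Theorem \ref{t3} with $\delta/3$ in place of $\delta$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t4}]
The number of solutions is
\[
\frac1p\sum_{a\in\F_p}\prod_{i=1}^sf(aP_i;X).
\]
The term $a=0$ contributes $X^s/p$. By Theorem \ref{t1} with $\delta/2$ in place of $\delta$, each of the other products is $O(X^{s-k^{\delta/2}})$. For large $k$ this is $O(X^sp^{-2})$, as required.
\end{proof}

\end{document}
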